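\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Def}{Definition}[section]
\newtheorem{Rm}{Remark}[section]
\newtheorem{Q}{Question}
\newtheorem*{Main}{Main Theorem}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\eps{\varepsilon}
\def\gm{\gamma}
\def\dt{\delta}
\def\sg{\sigma}
\def\al{\alpha}
\def\br{\mathbf r}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{A short proof of the stretched exponential bound on the number of
periodic points for prevalent diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

For a smooth map $f$ of a compact manifold into itself, put
\[
P_n(f)=\#\{x:\ f^n(x)=x\}.
\]
\begin{Q}
What upper bound on $P_n(f)$ holds when $f$ is typical?
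\end{Q}

Artin and Mazur \cite{AM} found a dense set of diffeomorphisms whose
isolated periodic points grow in number at most exponentially. In finite
smoothness, Kaloshin \cite{K1} showed that one may also require all periodic
points to be hyperbolic. In the sense of Baire category there is no bound at
all: for $2\le r<\infty$ and in dimension at least two, there is an open set
of $C^r$ diffeomorphisms in which a generic element exceeds any prescribed
growth rate along a subsequence \cite{K2}. Arnold \cite[Problem 1992-13]{A}
asked whether exponential growth is typical in a probabilistic sense. For
Baire generic finite-parameter families of finite smoothness, Berger \cite{B}
showed that the answer is negative.

Kaloshin and Hunt obtained a positive result for prevalence, the notion of
``almost every'' introduced in \cite{HSY}. Following Gromov \cite{G} and
Yomdin \cite{Y}, they control $P_n(f)$ through a quantitative form of
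hyperbolicity. For an $N\times N$ matrix $L$ and a map $f$ of a domain in
$\R^N$, set
\[
\gm(L)=\min\{|Lv-\omega v|:\ v\in\C^N,\ \omega\in\C,\ |v|=|\omega|=1\},
\qquad
\gm_n(f)=\inf_{f^n(x)=x}\gm(df^n(x)).
\]
Their theorem says that {\em almost every analytic perturbation of a
$C^{1+\rho}$ diffeomorphism satisfies $\gm_n>\exp(-Cn^{1+\dt})$ and
$P_n<\exp(Cn^{1+\dt})$}. It was announced in \cite{KH1}, and its proof is the
subject of the long paper \cite{KH2} and the sequel \cite{KH3}. As outlined in
\cite{KH1}, that proof is an induction on the period. It sorts trajectories
into three classes according to their close returns, and it counts
pseudotrajectories while tracking the distortion of interpolation coordinates
in spaces of polynomials of growing dimension.

We give a self-contained proof, for all dimensions and all $\rho>0$ at once.
It has no induction on the period, no classification of trajectories and no
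interpolation coordinates. The tools are the finite Fourier transform, the
pigeonhole principle and Fubini's theorem. The argument does not use
invertibility, and it gives a sharper bound: for the standard example of the
perturbation measure, $n^{1+\dt}$ improves to $n\log^{N+2}(2n)$.

Several ideas are borrowed. From Kaloshin and Hunt \cite{KH1,KH2} we take the
product of distances along a trajectory, the choice of a favorable point of
the trajectory, the passage to a grid, and the perturbation by a polynomial
with double zeros at the other points. Lemma \ref{gap} is a quantitative
relative of the fact that periods of orbits near a fixed point are governed by
the roots of unity in its spectrum, which goes back to Shub and Sullivan
\cite{SS} and to Chow, Mallet-Paret and Yorke \cite{CMY}. The halving argument
in Lemma \ref{product} resembles Vishkin's deterministic sampling in string
matching \cite{V}. No result of these papers is used below.

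\section{Formulation of Main Results}

We use the setting of \cite{KH1}. Let $B^N$ be the closed unit ball of $\R^N$.
To a family $\eps=\{\eps_\al\}$ of vectors in $\R^N$, indexed by multiindices
$\al\in\Z_+^N$, associate
\[
\phi_\eps(x)=\sum_\al\eps_\al x^\al,\qquad
\|\eps\|_k=\Big(\sum_{|\al|=k}\binom k\al^{-1}|\eps_\al|^2\Big)^{1/2}.
\]
Let $\br=\{r_k\}_{k\ge0}$ be a nonincreasing sequence of positive numbers
tending to zero. The {\em Hilbert brick}
\[
HB^N(\br)=\{\eps:\ \|\eps\|_k\le r_k\text{ for all }k\ge0\}
\]
is a product of finite-dimensional balls, one for each degree. Let $\mu$ be
the product of the normalized Lebesgue measures on these balls. Given
$f:B^N\to\R^N$, write $f_\eps=f+\phi_\eps$.

\begin{Def}
The size $\br$ is admissible for $f$ if
\begin{itemize}
\item[A)] $\phi_\eps$ is analytic on $B^N$ for every $\eps\in HB^N(\br)$;
\item[B)] $f_\eps$ maps $B^N$ diffeomorphically into its interior for every
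$\eps\in HB^N(\br)$;
\item[C)] $r_k\exp(Ck^{1+\dt})\to\infty$ as $k\to\infty$, whenever $C,\dt>0$.
\end{itemize}
\end{Def}

\begin{Main}[Kaloshin--Hunt]
Let $0<\rho\le\infty$, let $f$ be a $C^{1+\rho}$ diffeomorphism of $B^N$ into
its interior, and let $\br$ be admissible for $f$. For each $\dt>0$ and
$\mu$-almost every $\eps$, there is $C=C(\eps,\dt)>0$ with
\[
\gm_n(f_\eps)>\exp(-Cn^{1+\dt}),\qquad P_n(f_\eps)<\exp(Cn^{1+\dt})
\qquad\text{for all }n\ge1.
\]
\end{Main}

We prove the following stronger statement. Put
\[
\ell_n=\log(2n)+\max_{1\le k\le n}\frac1k\log^+\frac1{r_{2k}} .
\]

\begin{Thm}\label{general}
Let $0<\rho\le1$. Suppose that $f_\eps$ is a $C^{1+\rho}$ map of $B^N$ into
itself for every $\eps\in HB^N(\br)$. Then for $\mu$-almost every $\eps$ there
is $C>0$ such that, for all $n\ge1$ and all $x\in B^N$,
\begin{gather}
\max\big\{|f_\eps^n(x)-x|,\ \gm(df_\eps^n(x))\big\}>\exp(-Cn\ell_n^{N+2}),
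\label{hyp}\\
P_n(f_\eps)<\exp(Cn\ell_n^{N+2}).\label{count}
\end{gather}
\end{Thm}

Condition C) gives $\ell_n=O(n^\dt)$ for every $\dt>0$. Hence Theorem
\ref{general}, applied with $\min(\rho,1)$ in place of $\rho$, implies the
Main Theorem.

\begin{Rm}
Theorem \ref{general} also contains two other statements of \cite{KH1}: the
hyperbolicity of almost periodic points, and the theorem on noninvertible
interval maps. For the example $r_k=\tau/k!$ given there,
$\ell_n=O(\log(2n))$.
\end{Rm}

\section{Strategy of the proof}\label{strategy}

Suppose that a trajectory of length $n$ nearly closes up and is nearly
nonhyperbolic. We would like to destroy one of these properties by a
polynomial perturbation that acts at a single point of the trajectory. The
size of this polynomial is governed by the product of the distances from that
point to the others, and the difficulty is that the product may be tiny.

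{\it Stage 1} (Section \ref{secgap}). We find a divisor $k$ of $n$ such that
the trajectory repeats after $k$ steps far more accurately than after any
smaller number of steps.

{\it Stage 2} (Section \ref{secproduct}). Among $k$ consecutive points we find
one whose product of distances is not too small.

{\it Stage 3} (Section \ref{secgrid}). We round these $k$ points to a grid.
The result still nearly closes up and is still nearly nonhyperbolic.

{\it Stage 4} (Section \ref{secmeasure}). We show that few parameters admit
such a grid trajectory.

\medskip
We now fix conventions. Let $M\ge2$, and let $g:B^N\to B^N$ satisfy
\begin{equation}\label{H}
\|dg(x)\|\le M,\qquad\|dg(x)-dg(y)\|\le M|x-y|^\rho\qquad(x,y\in B^N).
\end{equation}
In Sections \ref{secgap}--\ref{secmeasure} we fix $n\ge1$ and a number
\[
T\ge K\log(2n),
\]
where $K$ is sufficiently large in terms of $N,\rho,M$ only. For any given
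constant $A=A(N,\rho,M)\ge1$ we may thus assume that
\begin{equation}\label{absorb}
(An)^{Ak}\le e^{kT/A}\qquad\text{for all }k\ge1.
\end{equation}
We use this finitely many times, usually without comment, to absorb powers of
$n$ and of $M^k$.

\begin{Def}
A $k$-cycle with error $\eta$ is a sequence $\{x_i\}_{i\in\Z}$ in $B^N$ with
$x_{i+k}=x_i$ and $|g(x_i)-x_{i+1}|\le\eta$ for all $i$.
\end{Def}

Since $1+M+\dots+M^{l-1}\le M^l$, such a cycle satisfies, for $l\ge0$,
\begin{equation}\label{lip}
|x_{i+l}-g^l(x_i)|\le M^l\eta,\qquad
|x_{i+l}-x_{j+l}|\le M^l\big(|x_i-x_j|+2\eta\big).
\end{equation}
Changing one factor at a time, we get for arbitrary points of $B^N$
\begin{equation}\label{prod}
\|dg(x_k)\cdots dg(x_1)-dg(y_k)\cdots dg(y_1)\|
\le kM^k\max_i|x_i-y_i|^\rho .
\end{equation}
In particular $dg^k$ is $\rho$-H\"older with constant $kM^{2k}\le M^{3k}$. So
if $y,y'\in B^N$ lie within distance $R$ of $x\in B^N$, then
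\begin{equation}\label{taylor}
|g^k(y)-g^k(y')-dg^k(x)(y-y')|\le M^{3k}R^\rho|y-y'| .
\end{equation}

\section{Fourier coefficients and the choice of a period}\label{secgap}

For a sequence $\{u_t\}_{t\in\Z/m}$ in $\C^N$ and an $m$-th root of unity
$\zeta$, write $\hat u(\zeta)=\frac1m\sum_t\zeta^{-t}u_t$.

\begin{Lm}\label{fourier}
Let $L$ be a complex $N\times N$ matrix. Suppose that $U=\max_t|u_t|>0$ and
$|u_{t+1}-Lu_t|\le\tau U$ for all $t\in\Z/m$. Then there is an $m$-th root of
unity $\zeta$ with $|\hat u(\zeta)|\ge U/m$ that lies within
$(\|L\|+1)(m\tau)^{1/N}$ of an eigenvalue of $L$.
\end{Lm}

\begin{proof}
Since $u_t=\sum_\zeta\zeta^t\hat u(\zeta)$, some $\zeta$ has
$|\hat u(\zeta)|\ge U/m$. The Fourier coefficient of $u_{t+1}-Lu_t$ at $\zeta$
is $(\zeta-L)\hat u(\zeta)$, and its norm is at most $\tau U$. So the least
singular value of $\zeta-L$ is at most $m\tau$, whence
$|\det(\zeta-L)|\le m\tau(\|L\|+1)^{N-1}$. This determinant is the product of
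the $N$ numbers $\zeta-\lambda$, where $\lambda$ runs over the eigenvalues.
\end{proof}

The next lemma replaces the induction on the period. Its idea is that each new
scale at which a cycle nearly repeats uses up an eigenvalue of one fixed
$N\times N$ matrix.

\begin{Lm}\label{gap}
Let $\{x_i\}$ be an $n$-cycle with error $\eta=\exp(-2nT^{N+2})$, and put
$D(p)=\max_i|x_{i+p}-x_i|$. There are a divisor $k$ of $n$ and a number
$\sg\in\{T,T^2,\dots,T^{N+1}\}$ such that
\[
D(k)\le e^{-k\sg T},\qquad D(p)>e^{-p\sg}\quad\text{for }0<p<k.
\]
\end{Lm}

\begin{proof}
The function $D$ is subadditive and $n$-periodic, and $D(n)=0$. For
$1\le j\le N+2$, let $k_j$ be the least positive integer with
$D(k_j)\le e^{-k_jT^j}$. Then $k_1\le\dots\le k_{N+2}\le n$.

We claim that $k_j$ divides every $q\ge1$ with $D(q)\le e^{-k_jT^j}$.
Otherwise $p=\gcd(k_j,q)\le k_j/2$. Writing $p\equiv ak_j+bq\pmod n$ with
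$0\le a,b<n$, we get $D(p)\le2ne^{-k_jT^j}\le e^{-pT^j}$, contrary to the
minimality of $k_j$. In particular $k_j$ divides $n$, and $k_1$ divides $k_j$.

If $k_j=k_{j+1}$ for some $j$, the lemma holds with $k=k_j$ and $\sg=T^j$.
Suppose instead that $k_1<\dots<k_{N+2}$, and write $k=k_1$, $m=n/k$. For
$j\le N+1$, the minimality of $k_{j+1}$ and the inequality $k_{j+1}\ge k_j+k$
give
\begin{equation}\label{scales}
D(k_j)>e^{-k_jT^{j+1}}\ge\sqrt\eta,\qquad D(k_{j+1})\le e^{-kT}D(k_j).
\end{equation}
Put $y_t=x_{tk}$ for $t\in\Z/m$, and $L=dg^k(x_0)$. All the points $y_t$ lie
within $ne^{-kT}$ of $x_0$.

Fix $j\le N+1$, and set
\[
q=k_j/k,\qquad u_t=y_{t+q}-y_t,\qquad U_j=\max_t|u_t|.
\]
By \eqref{lip}, $U_j\le D(k_j)\le M^k(U_j+2\eta)$. Since
$4M^k\eta\le\sqrt\eta\le D(k_j)$, it follows that
\begin{equation}\label{UD}
D(k_j)/(2M^k)\le U_j\le D(k_j).
\end{equation}
In particular $\eta\le2M^k\sqrt\eta\,U_j$. By \eqref{lip} and \eqref{taylor},
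\[
|u_{t+1}-Lu_t|\le M^{3k}(ne^{-kT})^\rho U_j+2M^k\eta\le e^{-\rho kT/2}U_j .
\]
Lemma \ref{fourier} provides an $m$-th root of unity $\zeta_j$ with
$U_j/n\le|\hat u(\zeta_j)|\le U_j$, whose distance to the spectrum of $L$ is
at most $(M^k+1)(ne^{-\rho kT/2})^{1/N}<1/n$. Now
$\hat u(\zeta_j)=(\zeta_j^q-1)\hat y(\zeta_j)$, so $\zeta_j^q\ne1$. Distinct
$m$-th roots of unity are at least $4/n$ apart, so
$1/n\le|\zeta_j^q-1|\le2$. Hence
\begin{equation}\label{amplitude}
U_j/(2n)\le|\hat y(\zeta_j)|\le nU_j .
\end{equation}

As $L$ has at most $N$ eigenvalues, two of $\zeta_1,\dots,\zeta_{N+1}$ are
within $1/n$ of the same eigenvalue, and therefore coincide. Say
$\zeta_i=\zeta_j$ with $i<j$. Then \eqref{amplitude} gives $U_i\le2n^2U_j$. By
\eqref{UD} and \eqref{scales},
\[
D(k_i)\le4n^2M^kD(k_j)\le4n^2M^ke^{-kT}D(k_i)<D(k_i),
\]
a contradiction.
\end{proof}

\section{A point with a large product of distances}\label{secproduct}

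\begin{Lm}\label{product}
Let $k\le n$ and $\sg\ge T$. Let $\{w_i\}$ be a $k$-cycle with error
$e^{-4k\sg}$ such that
\begin{equation}\label{aperiodic}
\max_i|w_{i+p}-w_i|\ge e^{-2p\sg}\qquad\text{for }0<p<k.
\end{equation}
Then there is $a\in\Z/k$ such that $|w_i-w_a|\ge e^{-2k\sg}$ for all
$i\in\Z/k\setminus\{a\}$, and
\[
\prod_{i\in\Z/k\setminus\{a\}}|w_i-w_a|\ge e^{-4k\sg\log_2k}.
\]
\end{Lm}

\begin{proof}
For a nonempty set $S\subset\Z/k$ put $h(S)=e^{-4k\sg/|S|}$. Call $S$
{\em isolated} if $|w_i-w_j|\ge\sqrt{h(S)}$ whenever $i\in S$ and $j\notin S$.

Let $S$ be isolated with $|S|\ge2$, and write $h=h(S)$. Join $i,j\in S$ by an
edge if $|w_i-w_j|<h$. We claim that this graph is disconnected.

Suppose it is connected, so that $|w_i-w_j|\le kh$ for all $i,j\in S$. By the
pigeonhole principle there are $b$ and $1\le p\le k/|S|$ with $b,b+p\in S$.
The error of the cycle is at most $h$, and $h^{-1/2}\ge e^{2p\sg}>3kM^p$. So
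\eqref{lip} gives
\begin{equation}\label{step}
|w_{b+l+p}-w_{b+l}|\le3kM^ph<\sqrt h\qquad\text{for }0\le l\le p.
\end{equation}
Since $b+p\in S$ and $S$ is isolated, the case $l=p$ shows that $b+2p\in S$.
We can therefore repeat the argument with $b+p$ in place of $b$, and so on.
Thus \eqref{step} holds for all $l\ge0$. As $\sqrt h\le e^{-2p\sg}$ and $p<k$,
this contradicts \eqref{aperiodic} and proves the claim.

Let $S'$ be a smallest component of the graph. Then $|S'|\le|S|/2$, and
\begin{equation}\label{sep}
|w_i-w_j|\ge h(S)\qquad\text{for }i\in S',\ j\notin S'.
\end{equation}
Since $h(S)\ge\sqrt{h(S')}$, the set $S'$ is again isolated.

Starting from the isolated set $S_0=\Z/k$, we obtain
$S_0\supset S_1\supset\dots\supset S_J=\{a\}$ with $J\le\log_2k$. By
\eqref{sep}, each $i\in S_j\setminus S_{j+1}$ satisfies
$|w_i-w_a|\ge h(S_j)\ge e^{-2k\sg}$. The product of the distances is therefore
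at least $\prod_{j<J}h(S_j)^{|S_j|}=e^{-4k\sg J}$.
\end{proof}

\section{Discretization by rounded trajectories}\label{secgrid}

Put $c=\rho/(20N^3)$. For $s>0$, fix a maximal $e^{-s}$-separated subset $Z_s$
of the open unit ball. It has at most $(3e^s)^N$ points. For $y\in\R^N$, let
$[y]$ be the point of $Z_s$ nearest to $y$, with ties broken by a fixed
ordering of $Z_s$. Then $|[y]-y|\le e^{-s}$ for $y\in B^N$.

\begin{Def}\label{baddef}
A tuple $(z_1,\dots,z_k)\in Z_s^k$ is $(k,s)$-bad for $g$ if
\begin{itemize}
\item[(a)] $z_{i+1}=[g(z_i)]$ for $1\le i<k$;
\item[(b)] $\prod_{i<k}|z_k-z_i|\ge e^{-cs}$;
\item[(c)] $|g(z_k)-z_1|\le e^{-s+cs}$;
\item[(d)] $\|dg(z_k)\|\le M$, and $dg(z_k)\cdots dg(z_1)$ has an eigenvalue
$\lambda$ with $\big||\lambda|-1\big|\le e^{-\rho s/(2N)}$.
\end{itemize}
\end{Def}

\begin{Prop}\label{reduction}
Let $g$ satisfy \eqref{H}, and let $\eta=\exp(-2nT^{N+2})$. Suppose that some
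$x\in B^N$ has $|g^n(x)-x|\le\eta$ and $\gm(dg^n(x))\le\eta$. Then $g$ has a
$(k,kT^j)$-bad tuple for some $1\le k\le n$ and $2\le j\le N+2$.
\end{Prop}

\begin{proof}
Extend $x_i=g^i(x)$, $0\le i<n$, to an $n$-cycle with error $\eta$. Take $k$
and $\sg$ from Lemma \ref{gap}, and put $s=k\sg T$. Both $D(k)$ and $\eta$ are
at most $e^{-s}$. We construct a $(k,s)$-bad tuple.

Let $\{w_i\}$ be the $k$-periodic extension of $x_0,\dots,x_{k-1}$. It is a
$k$-cycle with error $2e^{-s}\le e^{-4k\sg}$, and $|w_i-x_i|\le ne^{-s}$ for
all $i$. For $0<p<k$,
\[
\max_i|w_{i+p}-w_i|\ge e^{-p\sg}-2ne^{-s}\ge e^{-2p\sg}.
\]
So Lemma \ref{product} applies and gives an index $a$. Define
\[
z_{a+1}=[w_{a+1}],\qquad z_{i+1}=[g(z_i)]\quad(a<i<a+k),
\]
and extend $\{z_i\}$ with period $k$. We have
$|z_{a+1}-w_{a+1}|\le e^{-s}$, and
$|z_{i+1}-w_{i+1}|\le M|z_i-w_i|+3e^{-s}$ for $a<i<a+k$. Hence
\begin{equation}\label{round}
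|z_i-w_i|\le3M^ke^{-s}\qquad\text{for all }i.
\end{equation}

We check that $(z_{a+1},\dots,z_{a+k})$ is bad. Property (a) holds by
construction. Since $12M^ke^{-s}\le e^{-2k\sg}$, Lemma \ref{product} and
\eqref{round} give $|z_i-z_a|\ge\frac12|w_i-w_a|$. So the product in (b) is at
least $2^{-k}e^{-4k\sg\log_2k}\ge e^{-cs}$. By \eqref{round}, the distance in
(c) is at most $6M^{k+1}e^{-s}\le e^{-s+cs}$.

For (d), put $m=n/k$ and
\[
L=dg(z_{k-1})\cdots dg(z_0),\qquad
L_t=dg(x_{tk+k-1})\cdots dg(x_{tk})\quad(0\le t<m).
\]
Then $dg^n(x)=L_{m-1}\cdots L_0$. Since $|z_i-x_i|\le(n+3M^k)e^{-s}$,
inequality \eqref{prod} gives $\|L_t-L\|+\eta\le e^{-3\rho s/4}$. Choose
$|v|=|\omega|=1$ with $|dg^n(x)v-\omega v|\le\eta$, and choose $\xi$ with
$\xi^m=\omega$. Set
\[
u_0=v,\qquad u_{t+1}=\xi^{-1}L_tu_t\quad(0\le t<m-1),
\]
and regard $t$ as an element of $\Z/m$. Then
$|u_0-\xi^{-1}L_{m-1}u_{m-1}|\le\eta$ and $U=\max_t|u_t|\ge1$. Therefore
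\[
|u_{t+1}-\xi^{-1}Lu_t|\le e^{-3\rho s/4}U\qquad\text{for all }t\in\Z/m.
\]
By Lemma \ref{fourier} applied to $\xi^{-1}L$, some eigenvalue of $L$ is within
\[
(M^k+1)(ne^{-3\rho s/4})^{1/N}\le e^{-\rho s/(2N)}
\]
of the unit circle. The product $dg(z_{a+k})\cdots dg(z_{a+1})$ is a cyclic
rearrangement of $L$, so it has the same eigenvalues.
\end{proof}

\section{Perturbation at one point and the measure of bad parameters}
\label{secmeasure}

Let $E(k,s)$ be the set of $\eps\in HB^N(\br)$ for which $f_\eps$ has a
$(k,s)$-bad tuple. It is a Borel set, because it is defined by the values of
$f_\eps$ and $df_\eps$ at finitely many interior points of the ball.

\begin{Prop}\label{measure}
If $1\le k\le n$, $s\ge kT^2$ and $r_{2k}\ge e^{-kT}$, then
$\mu(E(k,s))\le e^{-cs}$.
\end{Prop}

\begin{proof}
By Fubini's theorem we may fix all $\eps_\al$ with $|\al|\ge2k$. Then
$f_\eps=g_\phi:=g_0+\phi$, where $g_0$ is fixed and $\phi$ belongs to the space
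$V$ of polynomial maps $\R^N\to\R^N$ of degree less than $2k$. Here
$\nu=\dim V\le N(2k)^N$, and $\phi$ is uniformly distributed in
\[
H=\{\phi\in V:\ \|\phi\|_j\le r_j\text{ for }0\le j<2k\}.
\]
The dilate $H'=(1+1/\nu)H$ satisfies $\vol H'\le e\vol H$.

For each $z=(z_1,\dots,z_k)\in Z_s^k$ satisfying (b), let
$\mathcal C_z\subset V$ be the set of $\phi$ for which $g_\phi$ satisfies (a).
Let $\mathcal E_z\subset\mathcal C_z$ be the set where (c) and (d) hold as
well. These conditions make sense for all $\phi\in V$. Since $z_1$ and $\phi$
determine the rest of the tuple through (a), {\em the sets $\mathcal C_z$ with
a given $z_1$ are pairwise disjoint}.

\smallskip
{\it The perturbation.} Fix $z$. For $u=(v,J)\in\R^N\times\R^{N\times N}$ put
\[
\psi_u(x)=Q(x)\big(v+J(x-z_k)\big),\qquad
Q(x)=\prod_{i<k}\frac{|x-z_i|^2}{|z_k-z_i|^2}.
\]
Then $\psi_u\in V$, and $\psi_u$ vanishes together with its derivative at
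$z_1,\dots,z_{k-1}$. So adding $\psi_u$ to $\phi$ preserves both the set
$\mathcal C_z$ and the matrix
$\Lambda=dg_\phi(z_{k-1})\cdots dg_\phi(z_1)$, where $\Lambda=I$ if $k=1$. It
changes the pair $(g_\phi(z_k),dg_\phi(z_k))$ by $(v,\,J+v\,dQ(z_k))$. This is
a volume-preserving linear function of $u$.

Let $\mathcal U$ be the cube of those $u$ whose entries are at most $e^{-3cs}$
in absolute value, so that $\vol\mathcal U\ge e^{-6N^2cs}$. Write $|\cdot|_1$
for the sum of the norms of the coefficients of a polynomial. This norm is
submultiplicative and dominates every $\|\cdot\|_j$. The polynomial
$|x-z_i|^2$ has norm at most $4N$. For $u\in\mathcal U$, property (b) therefore
gives
\[
|\psi_u|_1\le(4N)^ke^{2cs}\cdot3N^2e^{-3cs}\le e^{-kT}/\nu\le r_{2k}/\nu .
\]
As $\br$ is nonincreasing, we conclude that
\begin{equation}\label{inside}
(\mathcal E_z\cap H)-\psi_u\subset\mathcal C_z\cap H'
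\qquad\text{for }u\in\mathcal U.
\end{equation}

\smallskip
{\it Few values of $u$ are bad.} Put $\theta=e^{-\rho s/(2N)}=e^{-10N^2cs}$.
For any matrix $\Lambda$, consider the set of real matrices $X$ with
$\|X\|\le M$ such that $X\Lambda$ has an eigenvalue of modulus in
$[1-\theta,1+\theta]$. It lies in the Euclidean ball of radius $R=M\sqrt N$ in
$\R^{N\times N}$. The eigenvalues of $X\Lambda$ scale linearly along each ray
from the origin. So the set meets each ray in at most $N$ intervals, each of
length at most $R(1-\frac{1-\theta}{1+\theta})\le2R\theta$. By polar
coordinates, its volume is at most a constant times $\theta$, uniformly in
$\Lambda$.

Condition (d) confines $dg_\phi(z_k)$ to this set, and condition (c) confines
$g_\phi(z_k)$ to a ball of radius $e^{-s+cs}$. Hence, for every
$\phi\in\mathcal C_z$,
\begin{equation}\label{fiber}
\vol\{u:\ \phi+\psi_u\in\mathcal E_z\}\le Ae^{-Ns+Ncs}\theta,
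\qquad A=A(N,M).
\end{equation}

\smallskip
{\it Summation.} By translation invariance, Fubini's theorem, \eqref{inside}
and \eqref{fiber},
\[
\vol(\mathcal U)\vol(\mathcal E_z\cap H)
=\int_V\int_{\mathcal U}\mathbf 1_{\mathcal E_z\cap H}(\phi+\psi_u)\,du\,d\phi
\le Ae^{-Ns+Ncs}\theta\,\vol(\mathcal C_z\cap H').
\]
By disjointness, $\sum_z\vol(\mathcal C_z\cap H')\le|Z_s|\vol H'
\le3^Ne^{Ns+1}\vol H$. Therefore
\[
\sum_z\frac{\vol(\mathcal E_z\cap H)}{\vol H}
\le3^NeA\,e^{(N+6N^2-10N^2)cs}\le3^NeA\,e^{-3cs}\le e^{-cs}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{general}}

For every $\eps$, the map $f_\eps$ satisfies \eqref{H} with some integer
$M\ge2$. It thus suffices to fix $M$ and consider only the parameters for
which \eqref{H} holds with this $M$.

For each $n$ take $T=K\ell_n$. Then $T\ge K\log(2n)$, and $r_{2k}\ge e^{-kT}$
for $1\le k\le n$. Suppose that \eqref{hyp} fails for some $n$ and $x$ with
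$C=2K^{N+2}$. By Proposition \ref{reduction}, $\eps$ then belongs to
\[
\bigcup_{n\ge1}\ \bigcup_{k=1}^n\ \bigcup_{j=2}^{N+2}E\big(k,k(K\ell_n)^j\big).
\]
By Proposition \ref{measure}, this set has measure at most
\[
\sum_{n\ge1}(N+1)\,n\exp\big(-cK^2\log^2(2n)\big),
\]
which tends to zero as $K\to\infty$. So the parameters for which \eqref{hyp}
fails for every $C$ form a null set.

It remains to count periodic points, which we do by the argument of Gromov and
Yomdin. Let $g=f_\eps$ satisfy \eqref{hyp}, and put
$\gm=\exp(-Cn\ell_n^{N+2})$. If $x\ne y$ are fixed points of $g^n$, then
\eqref{hyp} and \eqref{taylor} give
\[
\gm\,|y-x|\le|dg^n(x)(y-x)-(y-x)|\le M^{3n}|y-x|^{1+\rho}.
\]
Thus the fixed points of $g^n$ are $(\gm M^{-3n})^{1/\rho}$-separated, and
comparing volumes yields
\[
P_n(g)\le\big(1+2(M^{3n}/\gm)^{1/\rho}\big)^N.
\]
After increasing $C$, both \eqref{hyp} and \eqref{count} hold. This proves
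Theorem \ref{general}, and with it the Main Theorem.\qed

\section{Conclusion}

We close with three comments on the scope of the proof.

$\bullet$ The brick enters only through the radius $r_{2k}$ and the inequality
$\vol H'\le e\vol H$. This is why no distortion estimate in the space of
polynomials is needed.

$\bullet$ Like the Main Theorem of \cite{KH1}, our statements concern the
ball. The passage to a closed manifold, by an embedding and a normally
contracting extension, is described in \cite{KH1}, and we have nothing to add
to it.

$\bullet$ The loss over exponential growth comes from the logarithm in Lemma
\ref{product}, the $N+1$ scales in Lemma \ref{gap}, and the decay of $r_k$.
The argument does not decide whether a purely exponential bound on $P_n$ is
prevalent.

\begin{thebibliography}{CMY}

\bibitem[A]{A} V. I. Arnold, {\it Arnold's Problems}, Springer and PHASIS,
2004.

\bibitem[AM]{AM} M. Artin, B. Mazur, On periodic points, Ann. of Math. 81
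(1965), 82--99.

\bibitem[B]{B} P. Berger, Generic family displaying robustly a fast growth of
the number of periodic points, Acta Math. 227 (2021); arXiv:1701.02393.

\bibitem[CMY]{CMY} S.-N. Chow, J. Mallet-Paret, J. A. Yorke, A periodic orbit
index which is a bifurcation invariant, in {\it Geometric Dynamics}, Lecture
Notes in Math. 1007, Springer, 1983, 109--131.

\bibitem[G]{G} M. Gromov, On the entropy of holomorphic maps, Enseign. Math.
49 (2003), 217--235.

\bibitem[HSY]{HSY} B. R. Hunt, T. Sauer, J. A. Yorke, Prevalence: a
translation-invariant ``almost every'' on infinite-dimensional spaces, Bull.
Amer. Math. Soc. 27 (1992), 217--238.

\bibitem[K1]{K1} V. Yu. Kaloshin, An extension of the Artin--Mazur theorem,
Ann. of Math. 150 (1999), 729--741.

\bibitem[K2]{K2} V. Yu. Kaloshin, Generic diffeomorphisms with superexponential
growth of number of periodic orbits, Comm. Math. Phys. 211 (2000), 253--271.

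\bibitem[KH1]{KH1} V. Yu. Kaloshin, B. R. Hunt, A stretched exponential bound
on the rate of growth of the number of periodic points for prevalent
diffeomorphisms, arXiv:math/0012224; published in two parts in Electron. Res.
Announc. Amer. Math. Soc. 7 (2001), 17--27 and 28--36.

\bibitem[KH2]{KH2} V. Yu. Kaloshin, B. R. Hunt, Stretched exponential
estimates on growth of the number of periodic points for prevalent
diffeomorphisms I, Ann. of Math. 165 (2007), 89--170.

\bibitem[KH3]{KH3} V. Yu. Kaloshin, B. R. Hunt, Stretched exponential
estimates on growth of the number of periodic points for prevalent
diffeomorphisms II, preprint (cited after \cite{B}; not consulted).

\bibitem[SS]{SS} M. Shub, D. Sullivan, A remark on the Lefschetz fixed point
formula for differentiable maps, Topology 13 (1974), 189--191.

\bibitem[V]{V} U. Vishkin, Deterministic sampling---a new technique for fast
pattern matching, Proc. 22nd ACM Symposium on Theory of Computing, 1990.

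\bibitem[Y]{Y} Y. Yomdin, A quantitative version of the Kupka--Smale theorem,
Ergodic Theory Dynam. Systems 5 (1985), 449--472.

\end{thebibliography}

\end{document}
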